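\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}

\begin{document}

\title[Vanishing sequences in multiparameter Hardy spaces]{Vanishing sequences in multiparameter Hardy spaces and Uchiyama's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

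\begin{abstract}
We determine the local structure of sequences that are bounded in multiparameter $H^1$ and tend to zero in $L^1$. We deduce, for any number of parameters, a necessary and sufficient condition for a system of singular integrals to characterize product $H^1$.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Fefferman and Stein \cite{FS}, an integrable function on $\R^n$ lies in $H^1$ exactly when its Riesz transforms are integrable. Dually, every BMO function is the sum of a bounded function and Riesz transforms of bounded functions. Janson \cite{J} showed that a vector $\theta$ of smooth homogeneous multipliers can replace the Riesz system only if $\theta(\xi)$ and $\theta(-\xi)$ are always linearly independent. Building on \cite{CT}, he also solved the corresponding problem for regular martingales. Uchiyama \cite{U} proved that Janson's condition is sufficient; see \cite{CG} for homogeneous groups.

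Behind these results is a question about sequences that are bounded in $H^1$ and tend to zero in $L^1$. Such sequences converge weak-star. By the theorem of Jones and Journ\'e \cite{JJ}, extended to several parameters by Pipher and Treil \cite{PT}, even almost everywhere convergence is enough for that. What can prevent them from converging in norm? In one parameter the obstruction has rank one: locally, the sequence is a fixed vector times a real function. The same phenomenon governs singular measures \cite{A,DR,ASW}.

Product $H^1$ is characterized by tensor products of Riesz systems \cite{GS,CF}, also on stratified groups \cite{CFLY}. For tensor products one can work in one variable at a time. For a general system this is impossible, because freezing a variable destroys the relations between the components. One-parameter characterizations can also fail on products, as Nehari's theorem does \cite{LPR}. We show that Uchiyama's theorem survives.

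\begin{thm}[Uchiyama's theorem in any number of parameters]\label{t:main}
Let $\theta=(\theta_1,\dots,\theta_m)$ be a smooth $\C^m$-valued function on $\prod_{i=1}^d(\R^{n_i}\setminus\{0\})$, homogeneous of degree zero in each $\xi_i$. Let $T=(T_1,\dots,T_m)$ be the corresponding multiplier operator. The following are equivalent.
\begin{enumerate}
\item[(i)] $\|f\|_{H^1}\le C\|Tf\|_1$ for all $f\in H^1(\R^{n_1}\times\dots\times\R^{n_d})$.
\item[(ii)] For every $\xi$, the $2^d$ vectors $\theta(\pm\xi_1,\dots,\pm\xi_d)$ are linearly independent.
\item[(iii)] Every element of product BMO equals $\sum_jT_j^*g_j$ with $g_j\in L^\infty$.
\end{enumerate}
If these hold, and $f$ and all the $T_jf$ are finite measures, then $f\in H^1$.
\end{thm}

The theorem rests on an answer to the question above. Consider a $d$-parameter martingale $F$ on a product of $q_i$-ary trees, with values in a real Hilbert space $\sH$. Let $Y_i\subset\R^{q_i}$ be the vectors with zero sum, and put $Y_S=\bigotimes_{i\in S}Y_i$ for $S\subset[d]=\{1,\dots,d\}$. The increment $D_RF$ on a rectangle $R$ is a tensor in $Y_{[d]}\otimes\sH$. Let $\cZ$ be the cone of all tensors
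\begin{equation}\label{e:cone}
\sum_a\rho_a\otimes b_a,\qquad \rho_a\in Y_{S_a},\quad b_a\in Y_{[d]\setminus S_a}\otimes\sH,
\end{equation}
where the sets $S_a$ are nonempty and \emph{pairwise disjoint}. Put
\[
|DF(x)|^2=\sum_{R\ni x}|D_RF|^2,\qquad \sigma F(x)^2=\sum_{R\ni x}\dist(D_RF,\cZ)^2 .
\]
Thus $\|DF\|_1$ is the martingale $H^1$ norm.

\begin{thm}[Structure of vanishing sequences]\label{t:str}
For every $\e>0$ there is $C=C(\e,q_1,\dots,q_d)$ such that
\begin{equation}\label{e:str}
\|\sigma F\|_1\le\e\|DF\|_1+C\|F\|_1 .
\end{equation}
The cone $\cZ$ is optimal. If $\dim\sH<\infty$ and $W$ is a closed cone, then $\|DF\|_1\le C\|F\|_1$ holds for all $F$ with increments in $W$ if and only if $W\cap\cZ=\{0\}$.
\end{thm}

For $d=1$, $\cZ$ is the cone of rank-one tensors, and we recover Janson's theorem. For $d>1$, a sequence can concentrate in some variables jointly and in others independently, and several of these behaviors can add up on one rectangle. The main task is to show that the variables split into disjoint groups, each of which acts as a single parameter.

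Section 2 contains definitions and the known results that we use. Theorem \ref{t:str} is proved in Section 3, where the key steps are Lemmas \ref{l:crit}, \ref{l:red} and \ref{l:rank}. The invariant functions of that section play the role of the cutoffs of small mean oscillation in \cite{JJ,PT}. Theorem \ref{t:main} is deduced in Section 4.

\section{Definitions}

An indexed family of functions is regarded as one $\ell^2$-valued function, so for a family $\|\cdot\|_1$ is the norm of $L^1(\ell^2)$. We write $\av f_R$ for an average and $M$ for the strong maximal operator.

\begin{defn}[Product $H^1$]
For $e=e_1\otimes\dots\otimes e_d$ and $k\in\Z^d$ put $e_{(k)}(x)=\prod_i2^{k_in_i}e_i(2^{k_i}x_i)$. Fix $\varphi_i$ with $\hat\varphi_i$ smooth, supported in $\frac12\le|\xi|\le2$, and $\sum_l\hat\varphi_i(2^{-l}\xi)=1$ for $\xi\neq0$. Then $H^1$ consists of those $f\in L^1$ for which $\|f\|_{H^1}=\|(\varphi_{(k)}*f)_k\|_1$ is finite. Its dual is product BMO, and multipliers as in Theorem \ref{t:main} are bounded on it; see \cite{CF}.
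\end{defn}

\begin{defn}[Martingales]
Let $X_i=(\Z/q_i)^N$ and $X=\prod X_i$, with normalized counting measure. The \emph{$i$-interval of generation $k$} through $x$ consists of the points that agree with $x$ in the first $k$ digits of $x_i$ and in all other coordinates. An \emph{$S$-rectangle} is a product of intervals in the directions $i\in S$. Let $E^i_k$ be the average over $i$-intervals of generation $k$, and let $\Delta^i_k=E^i_{k+1}-E^i_k$.

Let $D^i_kf(x)\in Y_i\otimes\sH$ be the list of values of $\Delta_k^if$ on the children of the interval of generation $k$ through $x$. It is constant on that interval. Put $D^if=(D^i_kf)_{0\le k<N}$, $D^S=\prod_{i\in S}D^i$ and $D=D^{[d]}$. The entry of $D^Sf$ belonging to an $S$-rectangle $R$ is $D_Rf$, and the corresponding martingale difference is $\Delta_Rf$. No constant will depend on $N$ or $\sH$.
\end{defn}

\begin{prop}\label{p:known}
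The following estimates are known.
\begin{enumerate}
\item[(a)] $\|(M(a_\alpha^{1/2})^2)_\alpha\|_1\le C\|(a_\alpha)_\alpha\|_1$ for $a_\alpha\ge0$.
\item[(b)] If the $g_\alpha$ are Hilbert-valued and $E^i_0g_\alpha=0$, then
\[
\|(\sup\nolimits_k|E_k^ig_\alpha|)_\alpha\|_{L^2(\ell^4)}\le C\|(|D^ig_\alpha|)_\alpha\|_{L^2(\ell^4)}.
\]
\item[(c)] If each $e_i$ has integral zero, then $\|(e_{(k)}*f)_k\|_1\le C\prod_i[e_i]\,\|f\|_{H^1}$, where
\[
[e]=\int(1+|x|)|e|\,dx+\sup_h|h|^{-1/2}\|e(\cdot+h)-e\|_1.
\]
\item[(d)] If $S_\omega$ is the square function of a random product dyadic lattice, then $\mathbb E\|S_\omega f\|_1\le C\|f\|_{H^1}$.
\end{enumerate}
\end{prop}

Part (a) is the Fefferman--Stein maximal inequality, and (b) combines the vector-valued Doob and Burkholder inequalities \cite{GR,R}. Part (c) is the Hilbert-valued $H^1\to L^1$ estimate under H\"ormander's condition \cite{GR}, applied in each variable in turn. Part (d) is due to Treil \cite{T}.

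\begin{defn}[Ultraproducts]
We pass to limits along a nonprincipal ultrafilter. An object given by a sequence is \emph{internal}, and inequalities valid for all terms remain valid for it. We write $\st a$ for the limit of an internal number $a$. It is \emph{finite} if $|\st a|<\infty$, and $a\approx b$ means $\st|a-b|=0$. We write $a\lesssim b$ if $a\le Kb$ for a finite $K$, which may depend on the point, and $a\asymp b$ if also $b\lesssim a$.
\end{defn}

An internal measure of finite mass induces a countably additive Loeb measure. We use the following standard facts \cite{Cu}. A measurable set differs from an internal one by a null set, and a null set lies in internal sets of arbitrarily small measure. Fubini's theorem holds. Finally there is \emph{overspill}: if internal functions $g_K$ converge in measure as $K\to\infty$ through finite values, then $g_K$ represents the limit for all sufficiently small infinite $K$.

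\section{Proof of the structure theorem}

We begin with a pointwise form of Davis's inequality, obtained by the classical summation by parts.

\begin{lem}\label{l:fac}
Let $f=(f_\alpha)$ with $E_0^if=0$. There is $c=(c_\alpha)$ with $\|c\|_1\le C\|D^if\|_1$ and
\[
|E^i_kf_\alpha|^2\le c_\alpha\Big(\sum_{l<k}|D^i_lf_\alpha|^2\Big)^{1/2}.
\]
In particular, $\sup_k|E_k^if_\alpha|\le K|D^if_\alpha|+c_\alpha/K$ for every $K>0$.
\end{lem}

\begin{proof}
Put $s_k^2=\sum_{l\le k}|D_lf_\alpha|^2$ and $g_\alpha=\sum_ks_k^{-1/2}\Delta_kf_\alpha$. Since $s_k=E_ks_k$, this is a martingale transform, and $|Dg_\alpha|^2\le2|Df_\alpha|$. Summation by parts gives $|E_kf_\alpha|\le2s_{k-1}^{1/2}\sup_l|E_lg_\alpha|$. Take $c_\alpha=4\sup_l|E_lg_\alpha|^2$ and use Proposition \ref{p:known}(b).
\end{proof}

We prove \eqref{e:str} by induction on $d$. For $d=0$ it is trivial. Suppose that it holds for fewer than $d$ parameters and fails for $d$. An ultraproduct of counterexamples gives an internal $F$ with
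\begin{equation}\label{e:bad}
\|DF\|_1=1,\qquad\|F\|_1\approx0,\qquad\|\sigma F\|_1\not\approx0 .
\end{equation}
Here $N$ is infinite, and we may assume that $E^i_0F=0$ for all $i$. Until we reach a contradiction, all functions are internal.

Let $\mathcal Ma=\big(\sum_{p\ge0}(2\|M\|_{L^2})^{-p}M^p(a^{1/2})\big)^2$ be Rubio de Francia's majorant. Put $\Phi=\mathcal M|DF|$ and $\Phi_R=\min_R\Phi$. Then $|DF|\le\Phi$, $\|\Phi\|_1\le4$, and
\begin{equation}\label{e:A1}
\av{\Phi^{1/2}}_R\le C\Phi_R^{1/2}
\end{equation}
for every rectangle. Let $\bP$ be the Loeb measure of $\Phi\,dx$. On $X$, ``a.e.'' refers to $\bP$. On a rectangle it refers to the Loeb measure of normalized counting measure. A point is \emph{typical} if it avoids a null set, which we enlarge as needed.

\begin{defn}
The \emph{depth} of a rectangle $R\ni x$ at $x$ is $\Phi(x)/\Phi_R$. If it is finite, $R$ is \emph{near} $x$. A generation is near $x$ in direction $i$ if the corresponding $i$-interval is.

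A function $g$ is \emph{dominated} if $\st\|(|g|-K\Phi)_+\|_1\to0$ as $K\to\infty$. We write $g\doteq g'$ if $|g-g'|/\Phi\approx0$ a.e.; for dominated functions this means $\|g-g'\|_1\approx0$. Let $\cD_S$ be the class of Hilbert-valued $f$ such that $E^i_0f=0$ for $i\in S$ and $D^Sf$ is dominated. Let $\cN_S=\{f\in\cD_S:f\doteq0\}$.
\end{defn}

By Lemma \ref{l:fac}, $\cD_S\subset\cD_{S'}$ for $S'\subset S$, and $\sup_k|E_k^if|$ is dominated for $f\in\cD_{\{i\}}$. Also $F\in\cN_{[d]}$.

Put $\Om_n=\{\Phi\ge2^n\}$, so that $\sum2^n|\Om_n|$ is finite. Let $\ka_n(x)=\ka^i_n(x)$ be the generation of the largest $i$-interval through $x$ inside $\Om_n$, with $\ka_n=N$ off $\Om_n$. These are increasing stopping times. Call $n$ a \emph{near level} if $2^n\le\Phi(x)\lesssim2^n$. For $g_n\ge0$,
\begin{equation}\label{e:lay}
\int\sum_{n:\,2^n\le\Phi\le K2^n}g_n\,\Phi\,dx\le K\sum_n2^n\int_{\Om_n}g_n .
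\end{equation}
So if the sum on the right is infinitesimal (or finite), then so is $g_n(x)$ for typical $x$ and near levels $n$. Conversely, suppose $g_n(x)\approx0$ for such $x,n$, and $\sum2^n\int_{\Om_n}g_n^2$ is finite. Then that sum is infinitesimal, by uniform integrability. We call these statements the \emph{layer principle}.

\begin{lem}\label{l:geo}
Let $x$ be typical.
\begin{enumerate}
\item[(a)] If $R$ is near $x$, then a.e.\ $y\in R$ is typical, and $R$ is near $y$.
\item[(b)] A product of intervals near $x$ is near $x$. Hence two typical points in a rectangle near both have the same near generations in every direction.
\item[(c)] If $g$ is dominated, replacing $\Phi$ by $\mathcal M(\Phi+|g|)$ does not change the null sets, the dominated functions, or the rectangles near $x$.
\item[(d)] If $f\in\cD_S$, the part of $D^Sf(x)/\Phi(x)$ carried by rectangles of depth greater than $K$ tends to $0$ as $K\to\infty$.
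\end{enumerate}
\end{lem}

\begin{proof}
(a) If $Z$ is internal and $R$ has depth at most $K$, then
\[
(|Z\cap R|/|R|)^2\le KM((\Phi1_Z)^{1/2})^2(x)/\Phi(x).
\]
The right side has $\bP$-integral at most $CK\bP(Z)$. So a given null set is null in every rectangle near a.e.\ $x$. The second claim follows from \eqref{e:A1}.

(b) Let $J$ be a maximal $j$-interval of $\Om_n$. For all but a fraction $\e$ of the $x\in J$, at least a fraction $\e$ of the $y\in J$ have $\ka^i_n(y)\le\ka^i_n(x)$. For such $x$, let $R$ be the product of $J$ and the maximal $i$-interval of $\Om_n$ through $x$. Then $|R\cap\Om_n|\ge\e|R|$, so $\Phi_R\ge c\e^22^n$ by \eqref{e:A1}. By \eqref{e:lay}, this proves the claim for two factors.

Now add a further near interval $L$ to a product of near intervals. By the case of two factors, the other intervals, translated to a.e.\ $y\in L$, are near $y$. By induction their product is near $y$. Now \eqref{e:A1} applies again.

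(c) The new majorant $\Psi$ is dominated, because $M\Phi^{1/2}\le C\Phi^{1/2}$ and $M$ is bounded on $L^2$. Thus $\Psi\asymp\Phi$ a.e., and the two Loeb measures are equivalent. If $R$ is near $x$ for one majorant, then by (a) the other is $\gtrsim\Phi(x)$ on half of $R$. Apply \eqref{e:A1}.

(d) By (c), assume $|D^Sf|\le\Phi$. As $\Phi\le C\Phi_R$ on three quarters of $R$,
\begin{equation}\label{e:en}
\sum_R|D_Rf|^2|R|/\Phi_R\le C\int|D^Sf|^2/\Phi\le C .
\end{equation}
So the square of the part in question has $\bP$-integral at most $C/K$.
\end{proof}

We will often use (c) to assume that $\sup_k|E_kf|+|D^if|\le\Phi$. The value $\Phi_I$ changes by a bounded factor when $I$ is replaced by its parent, so this gives
\begin{equation}\label{e:stop}
\sup_{k\le\ka_n}|E_kf|+\Big(\sum_{k<\ka_n}|D_kf|^2\Big)^{1/2}\le C2^n .
\end{equation}

\begin{defn}
A bounded function $u$ with values in a normed space is \emph{$i$-invariant} if, for typical $x$, $u(y)\approx u(x)$ for a.e.\ $y$ in every $i$-interval near $x$. It is \emph{$S$-invariant} if this holds for all $i\in S$. By Lemma \ref{l:geo} and Fubini's theorem, the same then holds on near $S$-rectangles. A set is invariant if its indicator is. We call $u$ \emph{constant} on an interval if $u(y)\approx u(y')$ for a.e.\ pair of its points.
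\end{defn}

\begin{lem}\label{l:inv}
Let $u=(u_\alpha)$ be bounded and Hilbert-valued, and let $x$ be typical.
\begin{enumerate}
\item[(a)] Suppose that $u$ is constant on a $j$-interval of generation $l$ near $x$. Then $u\approx u(x)$ a.e.\ on it and on each smaller interval through $x$, and $\sum_{k\ge l}|D^j_ku(x)|^2\approx0$. Conversely, if this sum is infinitesimal for all typical $x$ and near $l$, then $u$ is $j$-invariant.
\item[(b)] Let $u$ be $i$-invariant, let $j\ne i$, and let $A^su$ be one of
\[
(D^j_lu)_{l\ge s},\qquad(E^j_lu_l)_{l\ge s},\qquad(\max_{l\ge s}E^j_l|u_\alpha|)_\alpha .
\]
In the second case the labels $\alpha$ are generations. For near $s$, $|A^su(x)|$ is finite, and $A^su(y)\approx A^su(x)$ for a.e.\ $y$ in each $i$-interval near $x$. For the third array this also holds when $j=i$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $s_n$ be the first $k\ge\ka^j_n$ with $E_k|u-E_ku|^2\le\e$. By Doob's inequality,
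\[
\int_{\Om_n}\Big(\sup_{k\ge s_n}(E_k|u-E_{s_n}u|)^2+\sum_{k\ge s_n}|D_ku|^2\Big)\le C\e|\Om_n| .
\]
If $u$ is constant at generation $l\ge\ka_n$, then $s_n\le l$. Use \eqref{e:lay} and let $\e\to0$. For the converse, apply the layer principle to $g_n=\sum_{k\ge\ka_n}|D_ku|^2$. Here $\int g_n=q_j\int|u-E_{\ka_n}u|^2$, and $\int g_n^2\le C|\Om_n|$ by Burkholder's inequality.

(b) The operator $A^*=\sup_s|A^s|$ is bounded on $L^2$, and $A^su(x)$ depends only on $u$ on the $j$-interval of generation $s$. Finiteness follows from the layer principle applied to $A^*(u1_{\Om_n})^2$.

Put $e_n=u-E^i_{\ka_n}u$. Invariance gives $\sum2^n\int|e_n|^2\approx0$, so $A^*e_n\approx0$ at typical points and near levels. On an $\{i,j\}$-rectangle inside $\Om_n$, the function $E^i_{\ka_n}u$ does not depend on $x_i$. By Lemma \ref{l:geo}(b), for a suitable near level we therefore have
\[
|A^su(x)-A^su(y)|\le A^*e_n(x)+A^*e_n(y).
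\]
If $j=i$, the third array differs from $(|u_\alpha|)$ by at most $2A^*e_n$.
\end{proof}

We need a way to compare parallel slices.

\begin{defn}
Let $r\notin S$. An \emph{$S$-transport in direction $r$} is an internal bijection $\tau:U\to U'$ between $S$-invariant sets, of the form $\tau x=x+t(x)$ with $t(x)\in X_r$, such that for a.e.\ $x\in U$:
\begin{enumerate}
\item $x$ and $\tau x$ lie in an $r$-interval near both;
\item $t=t(x)$ a.e.\ on every $S$-rectangle near $x$.
\end{enumerate}
We require the same of $\tau^{-1}$. Write $\tau^*g=1_U\,g\circ\tau$.
\end{defn}

A transport preserves counting measure and changes $\Phi$ by a finite factor a.e. So $\tau^*$ preserves null sets, domination, and $i$-invariance for $i\in S$.

\begin{lem}\label{l:mod}
Let $\mathsf A$ be either $\tau^*$ for an $S$-transport, or multiplication by a bounded operator-valued function $A$ that is $S$-invariant in the operator norm. For every $f\in\cD_S$ there is $f'\in\cD_S$ with $D^{S'}f'\doteq\mathsf AD^{S'}f$ for all $S'\subset S$.
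\end{lem}

\begin{proof}
For multiplication take $f'=\sum_R\av A_R\Delta_Rf$. For a transport, put $D_Rf'=D_{R+t_R}f$ if more than half of $R$ lies in $U$ and has $t=t_R$, and put $D_Rf'=0$ otherwise. Assuming $|\tau^*D^Sf|\le\Phi$, the proof of \eqref{e:en} bounds the left side of \eqref{e:en} for $f'$. Thus $f'\in\cD_S$. In both cases the claim for $S'=S$ holds on near rectangles, and Lemma \ref{l:geo}(d) handles the others.

To descend one direction at a time, we show that $g,g'\in\cD_{\{i\}}$ and $D^ig'\doteq\mathsf AD^ig$ imply $g'\doteq\mathsf Ag$. By Lemma \ref{l:fac}, it suffices to check this for one such $g'$. For multiplication take
\[
g'=\sum_n(E_{\ka_n}A)(E_{\ka_{n+1}}g-E_{\ka_n}g).
\]
Here $E_{\ka_n}A\approx A$ at near levels, and the $n$th term is $O(2^n)$ by \eqref{e:stop}. For a transport take the $g'$ defined by the majority rule above. Then $\Delta_kg'=\tau^*\Delta_kg$ at near generations, and \eqref{e:stop} controls the rest.
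\end{proof}

\begin{defn}
An \emph{intensity in direction $j$} is a family $\beta=(\beta_l)$ with $0\le\beta_l=E_l^j\beta_l\le1$, such that $\sum_{k\ge l}\beta_k(x)$ is finite for typical $x$ and near $l$. Its \emph{total} is
\[
\Sigma_\beta(x)=\sup_{l\text{ near}}\ \st\sum_{k\ge l}\beta_k(x).
\]
Where the total is finite, put $\Sigma^l_\beta=\Sigma_\beta-\st\sum_{k>l}\beta_k$ for near $l$. We call $\beta$ \emph{$i$-invariant} if $\sum_{k\ge l}|\beta_k(y)-\beta_k(x)|\approx0$ for typical $x$, near $l$, and a.e.\ $y$ in each $i$-interval near $x$.
\end{defn}

If $u$ is $i$-invariant and $c>0$ is a small constant, then $c|D^j_lu|^2$ and $c|E^j_lu_l|^2$ are $i$-invariant intensities, by Lemma \ref{l:inv}(b).

The next lemma is the one-parameter theory. Part (b) is Janson's rank-one principle; compare the flat atoms of \cite{ASW}.

\begin{lem}\label{l:one}
Let $f\in\cN_{\{i\}}$ and $U_f=\{|D^if|/\Phi\not\approx0\}$.
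\begin{enumerate}
\item[(a)] At typical points of $U_f$, generation $0$ is not near, and $\sum_{k\le l}|D_kf|^2\gtrsim\Phi^2$ for every near $l$.
\item[(b)] $D^if\doteq\rho\otimes v$, where $\rho$ takes values in $\ell^2\otimes Y_i$, and $v$ is $\sH$-valued and $i$-invariant, with $|v|\approx1_{U_f}$ a.e.
\item[(c)] Let $\beta$ be an intensity in direction $i$. At typical points with $\Sigma_\beta<\infty$, if $l$ is near and $\Sigma^l_\beta>0$, then $\sum_{k\ge l}|D_kf|^2/\Phi^2\approx0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $f_k=E_kf$ and assume \eqref{e:stop}. Let $v_n=f_{\ka_n}/|f_{\ka_n}|$, with $0/0=0$. For a finite $p$ put $h_n=|f_{\ka_{n+p}}|$ and $e_n=f_{\ka_{n+p}}-h_nv_n$. Then $|e_n|^2\le2h_n(h_n-\av{f_{\ka_{n+p}},v_n})$, so
\[
\sum_n2^{-n}\int|e_n|^2\le C2^p\sum_n\big(\|f_{\ka_{n+p}}\|_1-\|f_{\ka_n}\|_1\big)\le C2^pp\|f\|_1\approx0 .
\]
The same holds for the maximal and square functions of $e_n$. Fix a typical $x$ and a near level $n$, and take $p$ with $\Phi(x)<2^{n+p}$. Up to errors infinitesimal relative to $\Phi(x)$, we obtain
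\begin{equation}\label{e:ray}
f_k=(E_kh_n)v_n\quad(k\ge\ka_n),\qquad(D_kf)_{k\ge\ka_n}=(D_kh_n)_{k\ge\ka_n}\otimes v_n .
\end{equation}
Stop the nonnegative martingale $E_kh_n$ at the first $k\ge\ka_n$ where it is at most $\e2^n$. Its remaining conditional variance is at most $C2^p\e4^n$. By \eqref{e:lay}, for typical $x$ and near $l$,
\begin{equation}\label{e:abs}
\frac{|f_l|}\Phi\approx0\quad\Longrightarrow\quad\frac{\sup_{k\ge l}|f_k|}{\Phi}\approx0\ \text{ and }\ \frac{\sum_{k\ge l}|D_kf|^2}{\Phi^2}\approx0 .
\end{equation}
By this, Lemma \ref{l:geo}(d) and Lemma \ref{l:fac}, a typical $x$ lies in $U_f$ exactly when $|f_{\ka_n}|\gtrsim\Phi$ for all sufficiently low near levels. Since $f_0=0$, Lemma \ref{l:fac} also gives (a). By \eqref{e:ray}, the $v_n(x)$ at these levels are infinitely close to each other. Let $v$ be their limit on $U_f$, and zero elsewhere. Points of one near interval share $f_{\ka_n}$ for low $n$, so $v$ is invariant. This proves (b).

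For (c), let $I_k$ be the interval of generation $k$ through $x$, and put
\[
\chi_l=\min\Big(1,\sum\{\beta_k:k\le l,\ \Phi_{I_k}\ge\Phi_{I_l}/K\}\Big)
\]
with $K$ small and infinite. Then $\chi_l=E_l\chi_l$. Where $\Sigma_\beta=\infty$, we have $\chi_l=1$ for near $l$. Elsewhere, by overspill, $\chi_l\approx\min(1,\Sigma_\beta^l)$ for near $l$, and the negative variation of $\chi$ over near generations is infinitesimal.

Let $\mu$ be the martingale part in the Doob decomposition of $|f_k|$. The increasing part has integral $\|f\|_1\approx0$, so $\sup_k|\mu_k-|f_k||\doteq0$. Also $|D\mu|\le C|Df|$. Hence $\mu'=\sum\chi_l\Delta_l\mu$ is dominated, and its integral is zero. Summation by parts and \eqref{e:stop} give, a.e.,
\[
-\st\frac{\mu'}\Phi=\lim_n\ \st\sum_{l>\ka_n}(\chi_l-\chi_{l-1})_+\frac{|f_l|}\Phi\ge0,
\]
where $n$ decreases through near levels. So the right side vanishes a.e.

Now let $x\in U_f$ be typical, with $\Sigma_\beta<\infty$ and $\Sigma^l_\beta>0$. Since $\st\chi_{\ka_n}\to0$, there must be a near $k\le l$ with $|f_k|/\Phi\approx0$. Apply \eqref{e:abs}. Off $U_f$ there is nothing to prove.
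\end{proof}

Invariant intensities produce transports. In particular, if an invariant function oscillates in another direction, its own oscillation provides transports that detect this.

\begin{lem}\label{l:crit}
Let $r\notin S$. Let $u$ be bounded and Hilbert-valued, with $u\circ\tau\approx u$ a.e.\ on the domain of every $S$-transport $\tau$ in direction $r$.
\begin{enumerate}
\item[(a)] If $\beta$ is an $S$-invariant intensity in direction $r$, then $u$ is $r$-invariant on $\{\Sigma_\beta=\infty\}$.
\item[(b)] If $u$ is $S$-invariant, then it is $r$-invariant.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta$ be an $S$-invariant intensity. Take independent $\omega_l$, uniform on a grid of mesh $N^{-2}$ in $[0,1]$. \emph{Mark} generation $l$ at $x$ if $\omega_l<\beta_l(x)$; this depends only on the $r$-interval of generation $l$. Let $s_a(x)$ be the $a$th largest mark, and let $V_a$ be an internal version of the set where it exists and is near.

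The probability that the marks $l\ge s$ differ at $x$ and $y$ is at most $\sum_{l\ge s}|\beta_l(x)-\beta_l(y)|+1/N$. So Fubini's theorem and Lemma \ref{l:inv}(a) show the following for a.e.\ $\omega$. Every near mark of a typical point is $s_a$ for some finite $a$. The set $V_a$ is $S$-invariant. For typical $x\in V_a$, we have $s_a=s_a(x)$ a.e.\ on $S$-rectangles near $x$. Fix such an $\omega$.

For $h\in X_r$, let $h^l$ be $h$ with its first $l$ digits replaced by zero. Define
\[
\tau x=x+h^{s_a(x)}\quad\text{on}\quad U=\{x\in V_a:\ \tau x\in V_b,\ s_b(\tau x)=s_a(x)\}.
\]
This map is injective, and its inverse has the same form with $(b,a,-h)$ in place of $(a,b,h)$. For random $h$, the point $x+h^{s_a(x)}$ is uniform in an interval near $x$. So for a.e.\ $h$ and a.e.\ $x\in V_a$, this point is typical and the interval is near it. By Lemma \ref{l:geo}(b) and the invariance of $V_a,s_a,V_b,s_b$, the map $\tau$ is an $S$-transport for a.e.\ $h$.

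Almost every $y$ in a marked interval near a typical $x$ has that mark equal to $s_b(y)$ for some finite $b$. By hypothesis and Fubini's theorem, $u$ is therefore constant on every marked interval near a typical point.

If $\Sigma_\beta(x)=\infty$, then almost surely every near interval lies in a marked near interval. So (a) follows from Lemma \ref{l:inv}(a).

For (b) take $\beta_l=c|D^r_lu|^2$. By Lemma \ref{l:inv}(a), $\sum_{k\ge l}\beta_k\approx0$ at every near mark $l$. Where $\Sigma_\beta>0$, this fails with positive probability. Thus $\Sigma_\beta=0$ a.e., and $u$ is $r$-invariant.
\end{proof}

Say that $G\in\cD_S$ has \emph{rank one} if $D^SG\doteq\rho\otimes v$ with $v$ in $\sH$ and $\rho$ in $\ell^2\otimes Y_S$. By a countable direct sum we mean $(2^{-p}G_p)_{p\le p_0}$, where $\|D^SG_p\|_1\le1$ and $p_0$ is small and infinite.

\begin{lem}\label{l:Q}
Let $\mathcal C\subset\cN_S$ consist of elements of rank one. Suppose that it is closed under countable direct sums, and under $S$-transports in the sense of Lemma \ref{l:mod}. Then there is $G_0\in\mathcal C$, with $D^SG_0\doteq\rho\otimes v$, having the following property. Let $Q(x)$ be the orthogonal projection onto $\rho(x)$ where $|D^SG_0|\gtrsim\Phi$, and zero elsewhere. Then $QD^SG\doteq D^SG$ for all $G\in\mathcal C$, and $Q\circ\tau\approx Q$ a.e.\ on the domain of every $S$-transport.
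\end{lem}

\begin{proof}
Using a countable sum, choose $G_0$ so that $\{|D^SG_0|\gtrsim\Phi\}$ has maximal measure. The first claim holds because $G_0\oplus G$ has rank one. For the second, take for $G$ the transports of $G_0$ by $\tau$ and by $\tau^{-1}$.
\end{proof}

We regard $Q$ as a bounded function with values in the Hilbert--Schmidt operators. By Lemmas \ref{l:mod} and \ref{l:one}, we may take $\mathcal C=\cN_{\{i\}}$. Call the resulting objects $G_i$ and $Q_i$, and put $C_i=\{Q_i\ne0\}$. For $i\ne j$, let $U_{ij}$ be the essential union of the sets $\{\Sigma_\beta=\infty\}$ over all $i$-invariant intensities $\beta$ in direction $j$.

\begin{lem}\label{l:graph}
The sets $C_i$ and $U_{ij}$ are invariant in every direction. Let $V$ be a non-null atom of the finite algebra that they generate, with $V\subset\bigcap_i C_i$. Then for each $i$ there is an intensity $\beta^i$ in direction $i$, with infinite total on $V$, which is $j$-invariant whenever $V\subset U_{ij}$. In particular, $V\subset U_{ij}$ if and only if $V\subset U_{ji}$.
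\end{lem}

\begin{proof}
The set $C_i$ is $i$-invariant by Lemma \ref{l:one}, and is preserved by $\{i\}$-transports. The set $U_{ij}$ is $i$-invariant by definition. It is $j$-invariant because the points of a $j$-interval of generation $l$ share $\beta_k$ for $k\le l$.

If $\tau$ is an $\{i,j\}$-transport, replace $\tau^*\beta_l$ by its median on each $j$-interval of generation $l$. At typical points this changes nothing for near $l$, and it gives an $i$-invariant intensity. So these transports preserve $U_{ij}$. Lemma \ref{l:crit}(b) now proves the first claim.

Put $w_l=\sum_{k\le l}|D_k^iG_i|^2$. Let $\beta^i_l=|D^i_lG_i|^2/w_l$ where $E^i_l1_V>\frac12$, and let $\beta_l^i=0$ elsewhere. By Lemma \ref{l:one}(a), this is an intensity. On $V$ we have $\prod_{l<k\le l'}(1-\beta^i_k)=w_l/w_{l'}$ for near $l<l'$. This tends to $0$ as the depth of $l$ grows, so the total is infinite.

On $V$, the intensity $\beta^i$ is determined at near generations by $Q_i$, and its sums over bounded depth depend continuously on $Q_i$. If $V\subset U_{ij}$, then $Q_i$ is $j$-invariant on $V$ by Lemma \ref{l:crit}(a). Hence $\beta^i$ is $j$-invariant.
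\end{proof}

Fix such a $V$. Call distinct directions $i,j$ \emph{linked} if $V\not\subset U_{ij}$. This defines a graph on $[d]$. If $i,j$ are linked, every $i$-invariant intensity in direction $j$ has finite total a.e.\ on $V$. The connected components of this graph will supply the sets $S_a$ in \eqref{e:cone}.

\begin{defn}
Let $a=(a_l)\ge0$ be dominated, and let $u=(u_l)\ge0$ range over bounded $i$-invariant $\ell^2$-valued functions. We call $a$ \emph{$i$-persistent} if $\inf_u\st\|(a-\Phi u)_+\|_1=0$. We call it \emph{$i$-transient} if $\min(a,\Phi u)\doteq0$ for all $u$.

For $j\in S$, the \emph{$j$-profile} of $D^SG$ is $(|D^j_lD^{S\setminus\{j\}}G|)_l$. We say that $G\in\cD_S$ is \emph{reduced} if $1_{X\setminus V}D^SG\doteq0$ and the $j$-profile of $D^SG$ is $i$-transient for all linked $i,j\in S$.
\end{defn}

If $a$ is both persistent and transient, then $a\doteq0$. By Lemma \ref{l:fac}, each of these properties passes from the $j$-profile of $D^SG$ to that of $D^{S'}G$, for $j\in S'\subset S$. Likewise, a reduced element of $\cD_S$ is reduced in $\cD_{S'}$.

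We also record a consequence of the inductive hypothesis. Applying it to $D^jG$ in the other $d-1$ directions gives
\begin{equation}\label{e:ind}
G\in\cD_{[d]},\quad D^jG\doteq0\quad\Longrightarrow\quad\sigma G\doteq0 .
\end{equation}

\begin{lem}\label{l:red}
Let $G\in\cN_{[d]}$ with $1_{X\setminus V}DG\doteq0$. By deleting some of the differences $\Delta_RG$, one obtains a reduced $G''\in\cN_{[d]}$ with $\sigma G''\doteq\sigma G$.
\end{lem}

\begin{proof}
Deleting differences preserves transience, so it suffices to treat one ordered linked pair $(i,j)$. Assume $|DG|+|D^jG|\le\Phi$.

\smallskip\noindent\emph{Step 1: the $j$-profile of $D^jG$ is $i$-transient.}
Let $u\ge0$ be $i$-invariant with $|u|\le1$. The intensity $\beta_l=(E_l^ju_l)^2$ has finite total on $V$. For near $s$, split the sum $\sum_{l\ge s}\beta_l^{1/2}|D^j_lG|/\Phi$ at the generation where the accumulated intensity first exceeds $\e$. The first part is at most $\e^{1/2}$. The second is infinitesimal by Lemma \ref{l:one}(c). By the layer principle,
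\[
\int\sum_lu_l|D^j_lG|=\sum_n\int\sum_{\ka_n\le l<\ka_{n+1}}\beta_l^{1/2}|D_l^jG|\approx0 .
\]
Its integrability hypothesis holds because the inner sum is at most $C2^n(\sum_{l\ge\ka_n}\beta_l)^{1/2}$, and $\int\sum_{l\ge\ka_n}\beta_l\le|\Om_n|$. Transience follows.

\smallskip\noindent\emph{Step 2: enlarging an invariant function.}
Let $u\ge0$ be $i$-invariant, let $r$ be any direction, and put $u^s_l=\max_{k\ge s}E^r_ku_l$. Define
\[
(u'_l)^2=u_l^2+\sum_s\frac{(u^s_l)^2-(u_l^{s+1})^2}{(1+|u^s|^2)^2},
\]
summing over $r$-generations $s<N$ of depth at most a small infinite $K$. Then $|u'|^2\le|u|^2+1$. By Lemma \ref{l:inv}(b), summation by parts and overspill, $u'$ is $i$-invariant. Moreover $u'\ge u^s/(1+|u^s|^2)$ for near $s$. So $u_l'(x)\gtrsim\av{u_l}_J$ for every $r$-interval $J$ near a typical $x$.

\smallskip\noindent\emph{Step 3: sorting the rectangles.}
Let $a$ be the $j$-profile of $DG$. Let $\mathfrak m$ be the Loeb measure on pairs $(l,x)$ with density $a_l(x)^2/\Phi(x)$. Using a countable sum, choose an $i$-invariant $u$ for which
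\[
B(u)=\{(l,x):a_l(x)\lesssim\Phi(x)u_l(x)\}
\]
has maximal $\mathfrak m$-measure, and let $B$ be an internal version of this set. Then $1_Ba$ is persistent, and $1_{B^c}a$ is transient.

Choose a rectangle $R$ with weight $|D_RG|^2|R|/\Phi_R$; the total weight is finite by \eqref{e:en}. Let $l$ be its $j$-generation. Choose $x$ uniformly in $R$, and obtain $y$ by resampling $x_r$ within $R$. By \eqref{e:A1}, almost surely $\Phi(x)\asymp\Phi(y)\asymp\Phi_R$. So the laws of $(l,x)$ and $(l,y)$ are absolutely continuous with respect to $\mathfrak m$.

By Proposition \ref{p:known}(a), $M(a_l^{1/2})^2\lesssim a_l$ holds $\mathfrak m$-a.e. Together with Chebyshev's inequality on $R$, this gives, almost surely,
\[
a_l(x)\asymp\av{a_l^{1/2}}_R^2\asymp a_l(y).
\]
If $(l,y)\in B(u)$, then almost surely the same is true for a positive fraction of the $r$-side $J$ of $R$ through $x$. Hence
\[
a_l(x)\lesssim\Phi(x)\av{u_l}_J\lesssim\Phi(x)u'_l(x).
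\]
By maximality, $B(u+u')=B(u)$ up to a null set, so $(l,x)\in B$. Changing one coordinate at a time, we find that for almost every $R$, the function $1_B(l,\cdot)$ is a.e.\ constant on $R$.

Let $G'$ be the sum of the $\Delta_RG$ over those $R$ on which this function has average greater than $\frac12$, and let $G''=G-G'$. The $j$-profile of $DG'$ is persistent, and that of $DG''$ is transient. The same then holds for $D^jG'$ and $D^jG''$. By Step 1, the profile of $D^jG'=D^jG-D^jG''$ is also transient. Thus $D^jG'\doteq0$. Hence $G'\doteq0$, and $\sigma G'\doteq0$ by \eqref{e:ind}.
\end{proof}

\begin{lem}\label{l:rank}
If $S$ is connected, then every reduced $G\in\cN_S$ has rank one.
\end{lem}

\begin{proof}
\emph{Step 1: if $G\in\cD_S$ is reduced and $D^{S'}G\doteq0$ for some nonempty $S'\subset S$, then $D^SG\doteq0$.}
If $S'\ne S$, choose linked $j\in S'$ and $i\in S\setminus S'$. Then $D^{S'}G\in\cN_{\{i\}}$, so $D^iD^{S'}G\doteq\rho\otimes v$ with $v$ $i$-invariant. Its $j$-profile is $|\rho|(|v_l|)_l$, which is $i$-persistent. It is also $i$-transient, so $D^{S'\cup\{i\}}G\doteq0$. Repeat until $S'=S$.

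\smallskip
Now let $G\in\cN_S$ be reduced. For $i\in S$ write $D^iG\doteq\rho_i\otimes v_i$ as in Lemma \ref{l:one}(b). The projection $P_i=v_i\otimes v_i$ of $\sH$ is $i$-invariant.

\smallskip\noindent\emph{Step 2: if $i,j\in S$ are linked, then $P_i$ is $j$-invariant.}
The intensity $\beta_l=c|D^j_lP_i|^2$ is $i$-invariant. Its total is finite on $V$ and zero off $V$. Let $\chi_l$ be the minimum of $1$ and the sum of the $\beta_k$ with $k\le l$ of depth at most a small infinite $K$. Then $\chi_l\approx\min(1,\Sigma_\beta^l)$ for near $l$, and $\chi_l\approx0$ for the other $l$. So the diagonal operator $\chi=(\chi_l)$ is $i$-invariant in norm. By Lemma \ref{l:one}(c), $\chi D^jG\doteq0$.

Lemma \ref{l:mod} now gives $g\in\cN_{\{i\}}$ with $D^ig\doteq\chi D^jD^iG$. As in Step 1, the $j$-profile of this function is both persistent and transient. Thus $\chi D^jH\doteq0$, where $H=D^iG$.

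Work in direction $j$, assuming \eqref{e:stop} for $H$. Let $s_n$ be the first $l$ with $\sum_{\ka_n\le k\le l}\beta_k>\e$, or $N$ if there is none. For finite $p$, consider $\sum_{s_n\le l<\ka_{n+p}}\Delta_lH$. Its square function is $O(2^{n+p})$, and it is infinitesimal relative to $2^n$ at typical points and near levels. By the layer principle and orthogonality,
\[
(H-E_{s_n}H)/\Phi\approx0
\]
at typical points and near levels.

Since $H/\Phi$ determines $P_i$, it follows that $P_i$ is constant on the interval of generation $s_n$ through a typical point. Lemma \ref{l:inv}(a) gives $\sum_{k\ge s_n}\beta_k\approx0$, so $\Sigma_\beta\le\e$. As $\e$ is arbitrary, $\Sigma_\beta=0$, and $P_i$ is $j$-invariant.

\smallskip\noindent\emph{Step 3: the $P_i$ coincide.}
For linked $i,j$, apply Lemma \ref{l:mod} to $1-P_i$ and the set $\{i,j\}$. We get a reduced $G'\in\cD_{\{i,j\}}$ with $D^iG'\doteq0$. By Step 1, $D^iD^jG'\doteq0$, so $(1-P_i)D^jG\doteq D^jG'\doteq0$. By symmetry, $P_i\approx P_j$ a.e.

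Since $S$ is connected, all the $P_i$ agree with one function $P$, which is then $S$-invariant. The same argument, applied to $1-P$ and the set $S$, gives $(1-P)D^SG\doteq0$.
\end{proof}

We can now prove the structure theorem.

\begin{proof}[Proof of Theorem \ref{t:str}]
To contradict \eqref{e:bad}, we show that $1_V\sigma F\doteq0$ for each non-null atom $V$ of the algebra in Lemma \ref{l:graph}. By Lemma \ref{l:mod} with $A=1_V$, we may assume that $1_{X\setminus V}DF\doteq0$. There are two cases.

\smallskip\noindent(i) \emph{$V$ misses some $C_j$.} Then $D^jF\doteq0$, and \eqref{e:ind} applies.

\smallskip\noindent(ii) \emph{$V\subset\bigcap_jC_j$.} By Lemma \ref{l:red}, we may assume that $F$ is reduced. Let $S$ be a connected component of the graph. The reduced elements of $\cN_S$ have rank one, and their class is closed under countable sums. It is also closed under $S$-transports, because these and their inverses preserve $V$ and $i$-invariance for $i\in S$. Let $Q$ and $\rho$ be given by Lemma \ref{l:Q} for this class.

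If $r\notin S$, then $r$ is linked to no element of $S$. So $\beta^r$ is $S$-invariant, with infinite total on $V$. By Lemma \ref{l:crit}(a), $Q$ is $r$-invariant.

Put $S^c=[d]\setminus S$. Apply Lemma \ref{l:mod} in the directions $S^c$, to the function $D^SF$ and the operator $1-Q$. Since $(1-Q)D^SF\doteq0$, we get $g\in\cN_{S^c}$ with $D^{S^c}g\doteq(1-Q)DF$.

By the inductive hypothesis, up to an error $\doteq0$, every increment of $g$ has the form \eqref{e:cone} with all $S_a\subset S^c$. Every entry of $QDF(x)$ has the form $\rho_k\otimes b$, where $\rho_k\in Y_S$ is an entry of $\rho(x)$. The sum of two such tensors lies in $\cZ$. So $\sigma F\doteq0$, and \eqref{e:str} is proved.

\smallskip
It remains to prove the statement about $W$. For fixed unit $\rho_a$, the tensors \eqref{e:cone} form the kernel of the product of the projections onto the $\rho_a^\perp$. Hence $\cZ$ is closed. If $W\cap\cZ=\{0\}$, compactness gives $|w|\le C\dist(w,\cZ)$ on $W$, and \eqref{e:str} yields $\|DF\|_1\le C\|F\|_1$.

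Conversely, let $0\ne w=\sum_{a=1}^p\rho_a\otimes b_a\in W$, with $0<\max|\rho_a|\le\frac12$. Regard tensors as functions of digits. Write $x^l_S$ for the $l$th digits in the directions $S$, and let $S_0=[d]\setminus\bigcup S_a$. Put $\mu^a_k=\prod_{l\le k}(1+\rho_a(x^l_{S_a}))$ and
\[
F=\sum_{k_1,\dots,k_p<N}\mu^1_{k_1}\cdots\mu^p_{k_p}\;w\big(x^{k_1+1}_{S_1},\dots,x^{k_p+1}_{S_p},x^1_{S_0}\big).
\]
The increments of $F$ lie in $W$, and $\|DF\|_1=|w|\prod_aL_a$ with $L_a=\|(\mu_k^a)_{k<N}\|_1$. The Riesz product $\mu^a_k$ has mean one and tends to zero a.e., so $L_a\to\infty$ as $N\to\infty$. In the term coming from $\rho_a\otimes b_a$, the sum over $k_a$ telescopes to $\mu^a_N-1$. By Lemma \ref{l:fac},
\[
\|F\|_1\le C\sum_a\prod_{a'\ne a}L_{a'}=o(\|DF\|_1).\qedhere
\]
\end{proof}

\section{Proof of the main result}

We first transfer \eqref{e:str} to Euclidean space. Let the $\psi_i$ be complex Schwartz functions on $\R^{n_i}$ with integral zero. For $t\in\R^d$ and $\C^m$-valued $F$, put
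\[
\psi^t=\bigotimes_i\operatorname{Re}(e^{\mathrm it_i}\psi_i),\qquad\sigma^\psi_kF(x)=\min_t|\psi^t_{(k)}*F(x)| .
\]

\begin{lem}\label{l:euc}
For every $\e>0$, $\|(\sigma_k^\psi F)_k\|_1\le\e\|F\|_{H^1}+C_{\e,\psi}\|F\|_1$.
\end{lem}

\begin{proof}
Approximate each $\psi_i$ first by a $C_0^\infty$ function and then by a step function. We obtain integers $a,p$, a number $0<\delta<2^{a-1}$, and functions $\psi_i'$ of integral zero, as follows. Each $\psi_i'$ is supported in $[-2^{a-1},2^{a-1}]^{n_i}$ and is constant on its $q_i=2^{pn_i}$ equal subcubes. Moreover $[\psi_i-\psi_i'(\cdot+h_i)]\le\e$ for $|h_i|_\infty\le\delta$.

Let $A_k(x)$ be the average of $\sigma_k^{\psi'}F$ over the box centered at $x$ with sides $2\delta2^{-k_i}$. By Proposition \ref{p:known}(c) and Minkowski's inequality,
\[
\|(\sigma_k^\psi F)_k\|_1\le C_\psi\e\|F\|_{H^1}+\|(A_k)_k\|_1 .
\]
Below, $C'$ may depend on $\psi'$ and $\delta$. Let $z_k(x)$ be the center of the rectangle $R\ni x$ with sides $2^{a-k_i}$ in a random product dyadic lattice. It is uniformly distributed in the box of that size centered at $x$. So $A_k(x)\le C'\,\mathbb E\,\sigma^{\psi'}_kF(z_k(x))$.

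Split the indices $k$ into residue classes modulo $p$. Each class gives a product of $q_i$-ary trees. The vector $(\psi')^t_{(k)}*F(z_k(x))$ is the contraction of $D_RF$ with real vectors $\lambda_i\cos t_i+\lambda_i'\sin t_i$, where $\lambda_i,\lambda_i'$ are fixed.

Every tensor \eqref{e:cone} is annihilated by one of these contractions. Indeed, the real number obtained by contracting $\rho_a$ vanishes for a suitable choice of the $t_i$ with $i\in S_a$, and the sets $S_a$ are disjoint. Hence $\sigma_k^{\psi'}F(z_k(x))\le C'\dist(D_RF,\cZ)$.

Apply \eqref{e:str}, with $\e'$ in place of $\e$, to finitely many generations on each top rectangle. Sum over the top rectangles and let the range of generations grow. By Proposition \ref{p:known}(a), the $q_i$-ary $H^1$ norms are at most $C'\|S_\omega F\|_1$. Minkowski's inequality and Proposition \ref{p:known}(d) give
\[
\|(A_k)_k\|_1\le C'\e'\|F\|_{H^1}+C'C_{\e'}\|F\|_1.
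\]
Now take $\e'=\e/C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Conditions (i) and (iii) are equivalent by the Hahn--Banach and open mapping theorems. For $s\in\{\pm1\}^d$, write $s\xi=(s_1\xi_1,\dots,s_d\xi_d)$.

\smallskip\noindent(ii)$\Rightarrow$(i). By compactness and homogeneity,
\begin{equation}\label{e:rank}
\Big|\sum_sz_s\theta(s\xi)\Big|\ge c\max_s|z_s| .
\end{equation}
Let $f\in H^1$ and $F=Tf$, and let $\eta>0$ be small. Suppose that $\hat\psi_i$ is supported within $\eta$ of a point $\xi^0_i$ with $\frac12\le|\xi_i^0|\le2$. Put $\psi_i^{+}=\psi_i$, $\psi_i^{-}=\bar\psi_i$, and $g_{s,k}=(\bigotimes_i\psi_i^{s_i})_{(k)}*f$. We claim that
\begin{equation}\label{e:pee}
|g_{s,k}|\le C_\eta M\big((\sigma^\psi_kF)^{1/2}\big)^2 .
\end{equation}
By dilation, take $k=0$ and omit it. Put
\[
w(y)=\prod_i(1+\eta|y_i|)^{2n_i},\qquad g^*(x)=\max_s\sup_y\frac{|g_s(x+y)|}{w(y)}<\infty .
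\]
Cut $\theta-\theta(s\xi^0)$ off smoothly at distance comparable to $\eta$ from $s\xi^0$. The resulting kernel has norm $O(\eta)$ in $L^1(w)$. So $|Tg_s-\theta(s\xi^0)g_s|\le C\eta g^*$. Also $|\nabla g_s|\le Cg^*$, with $C$ independent of $\eta$. Since
\[
\psi^t*F=2^{-d}\sum_se^{\mathrm is\cdot t}\,Tg_s,
\]
inequality \eqref{e:rank} gives
\[
\max_s|g_s(y)|\le C\inf_{|z-y|\le\eta}\sigma^\psi F(z)+C\eta g^*(y).
\]
The infimum is at most $C_\eta w(y-x)M((\sigma^\psi F)^{1/2})^2(x)$, and $g^*(y)\le w(y-x)g^*(x)$. Divide by $w(y-x)$ and take the supremum over $y$. For $\eta$ small enough, the last term is absorbed, and \eqref{e:pee} follows.

Fix such an $\eta$, and write each $\varphi_i$ as a finite sum of functions $\psi_i$ of this kind. By \eqref{e:pee}, Proposition \ref{p:known}(a) and Lemma \ref{l:euc},
\[
\|f\|_{H^1}\le C\e\|Tf\|_{H^1}+C_\e\|Tf\|_1 .
\]
Since $T$ is bounded on $H^1$, a small $\e$ gives (i).

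If $f$ and $Tf$ are finite measures, apply (i) to $f^L=\sum_{|k|_\infty\le L}\varphi_{(k)}*f$. The norms $\|Tf^L\|_1$ are bounded, so $\|(\varphi_{(k)}*f)_k\|_1<\infty$. Then $f^L$ converges in $H^1$, and its limit has the same Fourier transform as $f$.

\smallskip\noindent(i)$\Rightarrow$(ii). Suppose that $\sum_sc_s\theta(s\xi^0)=0$, where $|\xi^0_i|=1$ and $c_{s^0}\ne0$. Let $\chi\in C_0^\infty(\R)$ equal one near zero, and define $\hat\mu(\zeta)=\chi(\zeta/L)-\chi(\zeta)$. Then $\|\mu\|_1\le C$, while the $L^1$ norm $\Lambda$ of the Hilbert transform of $\mu$ tends to infinity with $L$. Define $g$ on $\R^d$ by
\[
\hat g(\zeta)=c_s\,s_1\cdots s_d\prod_i\hat\mu(\zeta_i),\qquad s_i=\operatorname{sign}\zeta_i .
\]
Let $T^0$ be the multiplier $\theta(s\xi^0)$ on $\R^d$. Expand $c_ss_1\cdots s_d\,\theta(s\xi^0)$ in monomials in $s$. The coefficient of $s_1\cdots s_d$ vanishes, so every term of $T^0g$ contains at most $d-1$ Hilbert transforms. Thus $\|T^0g\|_1\le C\Lambda^{d-1}$. On the other hand, the projection of $g$ to the orthant $s^0$ has $L^1$ norm at least $c\Lambda^d$.

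Write $x_i=(y_i,z_i)$ with $y_i=x_i\cdot\xi_i^0$, and put $n=\sum n_i$. Let $f_\delta(x)=g(y)\,\delta^{n-d}h(\delta z)$, where $\hat h\in C_0^\infty$ and $\|h\|_1=1$. After rescaling $z$, we see that $\|Tf_\delta\|_1\to\|T^0g\|_1$ as $\delta\to0$. The same argument applies to the multiplier $\prod_i\frac12(1+s_i^0\,\xi_i\cdot\xi^0_i/|\xi_i|)$, which maps $H^1$ to $L^1$. It gives $\liminf\|f_\delta\|_{H^1}\ge c\Lambda^d$. So (i) fails.
\end{proof}

\begin{rem*}
The proof of (ii)$\Rightarrow$(i) uses only \eqref{e:rank} and the bounds $|\partial^\alpha\theta|\le C_\alpha\prod|\xi_i|^{-|\alpha_i|}$. So it applies to symbols that are not homogeneous. It also applies to matrix symbols and vector-valued $f$, with vectors $z_s$ in \eqref{e:rank}.
\end{rem*}

\begin{rem*}
There are systems of $2^d+\lfloor(n-d)/2\rfloor$ operators that characterize $H^1$. Start from the product Riesz system. The lines spanned by the vectors $\sum z_s\theta(s\xi)$ form a smooth image of a manifold of dimension $n-d+2(2^d-1)$. If $m>2^d+(n-d)/2$, some line of $\C^m$ is missed, and passing to the quotient by it preserves (ii).

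By contrast, if all $n_i\ge4$, the Borsuk--Ulam theorem shows that a tensor product of one-parameter systems needs at least $3^d$ operators. On $\R^4\times\R^4\times\R^4$ the two numbers are $12$ and $27$.
\end{rem*}

\begin{rem*}
Pipher and Treil \cite{PT} conjectured that in every dual function space, bounded sequences that converge a.e.\ converge weak-star to the same limit. This needs further hypotheses. On $(0,1)$ let $f_\nu=\nu^21_{\{\nu x\bmod1<\nu^{-2}\}}-1$. Complete $C_0^\infty$ in the norm $\|\phi\|_2+\sup_\nu|\int f_\nu\phi|$. The completion is a space of $L^2$ functions. By the Hahn--Banach theorem, its dual consists of the integrable functions $g+\sum a_\nu f_\nu$ with $g\in L^2$ and $a\in\ell^1$. In this dual, $f_\nu$ is bounded and tends to $0$ weak-star, but $f_\nu\to-1$ a.e.
\end{rem*}

Our proof gives no explicit constant in \eqref{e:str}, and it does not construct the functions $g_j$ in Theorem \ref{t:main}. We expect a power-type estimate.

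\begin{conj*}
There is $\gamma>0$, depending only on $d$, such that $\|\sigma F\|_1\le C\|F\|_1^{\gamma}\|DF\|_1^{1-\gamma}$.
\end{conj*}

\end{document}
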